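# Shellability and constructibility of 3-spheres are NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 3$, it is NP-hard to distinguish shellable simplicial $d$-spheres from $d$-spheres that are not even constructible. This settles the complexity of shellability for spheres, a problem going back to Danaraj and Klee (1978), and shows that constructibility is NP-complete. Shellability also remains NP-complete for spheres that are given together with a construction.

## 1. Introduction

A pure $d$-dimensional simplicial complex is **shellable** if its facets can be ordered so that each facet after the first meets the union of its predecessors in a pure $(d-1)$-complex. It is **constructible** if it is a simplex, or the union of two constructible $d$-complexes whose intersection is a constructible $(d-1)$-complex. Shellable complexes are constructible.

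### Previous results

Danaraj and Klee [DK1, DK2] gave a linear-time shellability test for 2-dimensional pseudomanifolds. They raised the problem in higher dimensions, with spheres as a main case of interest.

Goaoc, Paták, Patáková, Tancer and Wagner [GPPTW] proved that shellability of general 2-complexes is NP-complete. Santamaría-Galvis and Woodroofe [SW] then asked explicitly whether shellability of 3-balls or 3-spheres is in P. The strongest previous result is due to Paták and Tancer [PT], who proved NP-hardness for $d$-balls, $d\ge3$. They left open the cases of spheres, closed manifolds and closed pseudomanifolds.

Constructibility can be decided efficiently for 3-balls with at most two interior vertices [Hac]. We know of no previous hardness result for it, even for general complexes. The first constructible sphere that is not shellable was found only recently, by Benedetti and Menara [BM].

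### New results

An instance of SET SPLITTING is a family $E_1,\dots,E_m$ of subsets of $\{1,\dots,n\}$, each of size at least two. It is *splittable* if the elements can be coloured red and blue so that no $E_j$ is monochromatic. Deciding this is NP-complete ([Lo]; [GJ, problem SP4]).

**Theorem 1.** *Fix $d\ge3$. From an instance of SET SPLITTING one can compute in polynomial time a simplicial PL $d$-sphere that is shellable if the instance is splittable, and is not constructible otherwise. The same holds with $d$-balls in place of $d$-spheres.*

**Theorem 2.** *Fix $d\ge 3$. Shellability is NP-complete for constructible $d$-spheres, even when a construction is part of the input.*

In fixed dimension both properties are in NP, since a shelling or a full recursive construction has polynomial size. By Theorem 1, **both are NP-complete for $d$-spheres and $d$-balls**, and hence also for closed manifolds and closed pseudomanifolds. Every property lying between the two is NP-hard. The bound $d\ge3$ is optimal, because all 2-spheres and 2-balls are shellable.

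### Method and credit

The approach comes from Hadzihasanovic's oriented version of constructibility [Had]. There, a cell is a rewrite from an input hemisphere to an output hemisphere, a construction is recorded by a *merger tree*, and a cell can be replaced by a composite with the same input and output.

We build an ordinary triangulated ball that imposes such an input/output structure, up to reversal, on every merger tree of every 3-sphere containing it. Its direction stores one bit. We then substitute copies of this ball into a diagram of rewrites. No theorem of [Had] is needed as a black box.

The ball contains a knot, following the obstructions of [Li, HZ, EH, HS]. Lemma 5 is an analogue for merger trees of an alternation property that [BM] proves for shellings. The combinatorial reduction adapts ideas from Opatrny's hardness proof for betweenness [Op] and from Steel's use of two anchors to force a tree to behave like a path [St].

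## 2. Preliminaries

All spaces and maps are piecewise linear. We use the following standard facts [Bj, §11; DK1].

- **(F1)** A constructible complex is strongly connected. If each of its ridges lies in at most two facets, it is a PL ball or sphere.
- **(F2)** Shellability and constructibility pass to links, cones and suspensions. So a complex has either property if and only if its cone does, and if and only if its suspension does.
- **(F3)** Triangulated 2-disks and 2-spheres are shellable, and shellings can be found in polynomial time. If $A$ is a disk in a triangulated 2-sphere, a shelling of $A$ followed by a reversed shelling of the complementary disk is a shelling of the sphere.

### Merger trees

A construction of a 3-sphere $S$ gives a rooted binary tree $T$, its **merger tree**. The nodes are subcomplexes, the root is $S$, and the leaves are the tetrahedra. Each inner node is the union of its two children, whose intersection is a constructible 2-complex. By (F1), every node other than the root is a 3-ball.

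Deleting an edge of a tree leaves two subtrees, which we call **complementary halves**. A shelling gives a merger tree whose inner nodes form a path.

### Triangulating cell complexes

Let $X$ be a 3-dimensional regular cell complex. Let $Y$ be a subcomplex of dimension at most two that is a simplicial complex. In order of increasing dimension, replace each cell outside $Y$ by the cone over its already subdivided boundary. Call the result $X_Y$.

Each simplex of $X_Y$ is the join of a simplex $\sigma\in Y$, possibly empty, with the centres of cells $c_1,\dots,c_k\notin Y$, where $\sigma<c_1<\dots<c_k$. Hence $X_Y$ is a simplicial complex containing $Y$.

**Lemma 3.** *Let $Q_1,\dots,Q_k$ be 3-cells of $X$. Suppose each $Q_i$ with $i>1$ meets the union of its predecessors in a disk or in all of $\partial Q_i$. Then their union, triangulated as in $X_Y$, is shellable. If $Q_k$ is attached along all of its boundary, the shelling can end at any prescribed tetrahedron of $Q_k$.*

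*Proof.* Let $A$ be the attaching set of $Q_i$, empty for $i=1$, and let $c$ be the centre of $Q_i$. By (F3), shell $\partial Q_i$ with the triangles of $A$ first. Add the tetrahedra $c*\theta$ in this order.

The tetrahedron $c*\theta$ meets the earlier tetrahedra of $Q_i$ in the cone over a union of edges of $\theta$, or not at all if it is the first. If $\theta\subset A$, the earlier cells contribute the triangle $\theta$. Otherwise they contribute nothing further, because all triangles of $A$ have already appeared. So the order is a shelling. For the last assertion, (F3) gives a shelling of $\partial Q_k$ ending at any given triangle. ∎

### Stacks of rewrites

Let $F$ be a 2-disk or a 2-sphere. Consider regular cell decompositions $\Sigma_0,\dots,\Sigma_k$ of $F$ and disks $D_1,\dots,D_k$. Assume that $D_i$ is a subcomplex of both $\Sigma_{i-1}$ and $\Sigma_i$, and that these decompositions agree outside $\operatorname{int}D_i$. We allow $\Sigma_{i-1}=\Sigma_i$.

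Choose functions $g_i\ge0$ on $F$ that are positive exactly on $\operatorname{int}D_i$. Put $f_0=0$ and $f_i=g_1+\dots+g_i$. Draw $\Sigma_i$ on the graph of $f_i$ in $F\times\mathbb R$, and set
$$P_i=\{(p,z):p\in D_i,\ f_{i-1}(p)\le z\le f_i(p)\}.$$
We call the 3-ball $P_i$ a **pillow** with **support** $D_i$. Its boundary consists of a lower disk and an upper disk with a common rim. It meets $\{z\le f_{i-1}\}$ in its lower disk and $\{z\ge f_i\}$ in its upper disk. Attaching the pillows one at a time to $\Sigma_0$ gives a regular cell complex, the **stack**.

**Lemma 4 (interchange).** *Suppose all $\Sigma_i$ are equal. Reorder the pillows, keeping the relative order of any two whose supports have intersecting interiors. The stack built in the new order, from the same functions $g_i$, has exactly the same pillows.*

*Proof.* The position of $P_i$ depends only on $g_i$ and on the restrictions to $D_i$ of the earlier functions $g_j$. The function $g_j$ vanishes on $D_i$ unless $\operatorname{int}D_j$ meets $\operatorname{int}D_i$. ∎

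We call such a reordering **admissible**.

Let $\gamma$ be an arc in $D_i$ that meets $\partial D_i$ exactly in its endpoints, which are vertices. Cut $P_i$ into two 3-cells along the graph of $f_{i-1}+g_i/2$. Divide this middle disk into two 2-cells by a single edge lying over $\gamma$. We then say that the pillow **carries** $\gamma$. If such a pillow is attached along a disk within its lower disk, its two 3-cells can be attached one after the other, each along a disk.

## 3. A four-edge trefoil splits every merger tree

**Lemma 5.** *Let $T$ be a merger tree of a simplicial 3-sphere $S$. Let $C$ be a 4-cycle in $S$ that forms a trefoil, with consecutive edges $e_1,e_2,e_3,e_4$. Choose any tetrahedra $\tau_i\supset e_i$. Then some edge of $T$ separates $\tau_1,\tau_3$ from $\tau_2,\tau_4$.*

*Proof.* The trefoil group maps onto the symmetric group on three letters, with meridians going to transpositions. This gives a connected three-sheeted covering of $S\setminus C$, which has no continuous section. We assume the lemma fails and construct a section. We repeatedly use that two sections over a connected set coincide if they agree at one point.

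For a vertex or edge $a$ of $C$, let $O_a$ be its open star in $S$ with $C$ removed. The fundamental group of $O_a$ is generated by a meridian. A transposition fixes exactly one sheet, so there is exactly one section $s_a$ over $O_a$. If $w$ is an endpoint of an edge $e$ of $C$, then $O_e\subset O_w$ and $s_w$ restricts to $s_e$.

Let $B$ be a node of $T$ containing $a$. The link of an edge in $B$ is a path or a circle, and the link of a vertex is a disk or a sphere. Hence $O_a\cap B$ is nonempty and connected. Call a section over $B\setminus C$ *regular at $a$* if it agrees with $s_a$ on $O_a\cap B$. Agreement at one point suffices. In particular, for an edge $e$ of $C$ lying in $B$, regularity at $e$ is equivalent to regularity at either endpoint.

Put $I(B)=\{i:\tau_i\subset B\}$. By assumption, $I(B)$ is never $\{1,3\}$ or $\{2,4\}$. So the edges $e_i$ with $i\in I(B)$ form a connected or empty subgraph of $C$.

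**Claim.** For every node $B$, there is a section over $B\setminus C$ that is regular at all $e_i$ with $i\in I(B)$.

Suppose first that $I(B)=\varnothing$ or that $B$ is a leaf. In both cases $C\cap B\subset\partial B$, so $B\setminus C$ is contractible. A section therefore exists with any prescribed value at one point. If $B$ is a leaf and $I(B)\neq\varnothing$, choose it regular at one of the required edges. It is then regular at all of them, since they form a connected graph.

Now let $B$ have children $B_1,B_2$, with $I(B_1)\ne\varnothing$, and put $A=B_1\cap B_2$. Take a section $s_1$ for $B_1$ by induction. We choose a section $s_2$ for $B_2$ that agrees with $s_1$ on the interior of some triangle of $A$.

- If $I(B_2)=\varnothing$, prescribe its value at an interior point of a triangle of $A$.
- Otherwise take $s_2$ by induction. By connectedness, there are $i\in I(B_1)$ and $j\in I(B_2)$ such that $e_i$ and $e_j$ share a vertex $w$. Both sections are regular at $w$. Since $A$ is pure, $w$ lies in a triangle of $A$, and the sections agree on its interior.

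Let $\theta,\theta'$ be triangles of $A$ sharing an edge $e$, and suppose the sections agree on $\theta\setminus C$. We show that they agree on $\theta'\setminus C$. If $e$ is not an edge of $C$, they agree at its midpoint, which suffices.

Suppose $e=e_i$. The links of $e$ in $B_1$ and $B_2$ are edge-disjoint paths in the circle $\operatorname{lk}_S(e)$. They have two common vertices, coming from $\theta$ and $\theta'$, so they cover the circle. Thus $\tau_i$ lies in $B_1$ or $B_2$, and one of the two sections is regular at $e$. They agree on $\operatorname{int}\theta\subset O_e$, so both are regular at $e$. Hence they agree on $\theta'\setminus C$.

Since $A$ is strongly connected, $s_1$ and $s_2$ agree on $A\setminus C$. They glue to a section over $B\setminus C$ with the required regularity. This proves the claim. At the root it gives a section over $S\setminus C$, a contradiction. ∎

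## 4. A ball with an input and an output

Write $H_u=u*\partial(y_1y_2y_3)$ and $H_v=v*\partial(y_1y_2y_3)$. These are the two hemispheres of the boundary of a triangular bipyramid.

**Lemma 6.** *There is a regular cell decomposition $R$ of a 3-ball, with boundary $H_u\cup H_v$, an interior vertex $x$, and edges $ux$ and $xv$, such that:*

1. *each of the three 4-cycles $uxvy_i$ is a trefoil;*
2. *the 3-cells have an order $Q_1,\dots,Q_k$ in which each $Q_i$ meets $H_u\cup\bigcup_{j<i}Q_j$ in a disk, and meets $H_v\cup\bigcup_{j>i}Q_j$ in a disk.*

*Proof.* Traverse the standard trefoil diagram and mark four points as follows:
$$y_1,\quad U_1,\quad u,\quad O_2,\ U_3,\quad x,\quad O_1,\ U_2,\quad v,\quad O_3,\quad y_1.$$
Here $O_i$ and $U_i$ denote passing over and under at crossing $i$. The marked points cut the diagram into four simple arcs. At each crossing, the lower arc is the one that comes earlier in the list
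$$y_1u,\qquad xv,\qquad ux,\qquad vy_1. \tag{$*$}$$

Place the diagram in a triangle $F=y_1y_2y_3$ so that it meets $\partial F$ only at $y_1$. Add arcs from $u$ to $y_2$ and $y_3$ that, together with the arc $y_1u$, form a decomposition $\Sigma_u\cong H_u$ of $F$. In the same way, extend $vy_1$ to a decomposition $\Sigma_v\cong H_v$.

Choose thin disks around the arcs $xv$ and $ux$, with the endpoints of each arc on the rim of its disk. The first disk avoids $u$ and the second avoids $v$. Let $\Sigma$ be a common refinement of $\Sigma_u$ and $\Sigma_v$ in which both disks are subcomplexes and the sides of $F$ are not subdivided.

We can pass from $\Sigma_u$ to $\Sigma$ by six rewrites. For $i=1,2,3$, rewrite the union of the two 2-cells adjacent to $uy_i$, merely subdividing this edge as in $\Sigma$. Then rewrite the interior of each of the three 2-cells. The interiors of the six supports cover exactly $\operatorname{int}F\setminus\{u\}$. Symmetrically, six rewrites lead from $\Sigma$ to $\Sigma_v$, and the interiors of their supports cover exactly $\operatorname{int}F\setminus\{v\}$.

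Let $R$ be the stack consisting, in order, of:

- the six rewrites from $\Sigma_u$ to $\Sigma$;
- a pillow over the first thin disk, carrying $xv$;
- a pillow over the second thin disk, carrying $ux$;
- the six rewrites from $\Sigma$ to $\Sigma_v$.

The total height is positive exactly on $\operatorname{int}F$. So $R$ is a ball with bottom $H_u$ and top $H_v$, and the stacking order satisfies (2).

The height over $u$ stays zero until the edge $ux$ has been created. The height over $x$ is unchanged by the two middle pillows. The height over $v$ never changes after the first six rewrites. Therefore the four edges in $(*)$ join up to form a cycle, and its vertex $x$ is interior to $R$.

These edges are stacked in the order $(*)$, so the cycle projects to the trefoil diagram with the correct crossings. Finally, the path $uy_1v$ can be moved to $uy_iv$ across two boundary triangles. This proves (1). ∎

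Fix one such $R$. By (2), it can be traversed from either hemisphere to the other. The next lemma shows that every construction of a surrounding sphere separates its two poles.

**Lemma 7.** *Let a simplicial 3-sphere $S$ contain a triangulated copy of $R$ in which $\partial R$, $ux$ and $xv$ are not subdivided. Every merger tree $T$ of $S$ has complementary halves $h_u,h_v$, each containing at least two tetrahedra, such that for $w\in\{u,v\}$ every tetrahedron outside $R$ that contains $w$ belongs to $h_w$.*

*Proof.* Fix tetrahedra $\lambda\supset xv$ and $\mu\supset ux$. Both lie in $R$. Order the path in $T$ from $\lambda$ to $\mu$, and let $\pi$ be the nearest-node projection onto it. Let $\mathcal U$ be the set of tetrahedra of $S$ containing a triangle of $H_u$. Define $\mathcal V$ likewise from $H_v$.

Take $\sigma\in\mathcal U$ and $\rho\in\mathcal V$. Any two sides of the triangle $y_1y_2y_3$ share a vertex, so $\sigma\supset uy_i$ and $\rho\supset vy_i$ for some $i$. Lemma 5, applied to $uxvy_i$, gives an edge of $T$ separating $\lambda,\sigma$ from $\mu,\rho$. Hence $\pi(\sigma)<\pi(\rho)$.

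This holds for all pairs $\sigma,\rho$. So a single edge of the path gives complementary halves with
$$\mathcal U\cup\{\lambda\}\subset h_u,\qquad \mathcal V\cup\{\mu\}\subset h_v.$$

Consider the tetrahedra of $h_v$ that contain $u$. The corresponding triangles in the 2-sphere $\operatorname{lk}_S(u)$ form the link of $u$ in a node of $T$, or the complement of such a link. So they form a disk or the whole sphere. Any two of these tetrahedra are therefore joined by a chain within $h_v$, in which consecutive members share a triangle containing $u$.

One of these tetrahedra is $\mu\subset R$. If another lay outside $R$, a chain between them would cross a triangle of $H_u$. It would then contain a member of $\mathcal U\subset h_u$, which is impossible. The argument for $v$ is symmetric. ∎

## 5. From graph drawings to spheres

A **rod system** $\Gamma$ consists of the following data.

- A simple graph whose edges are divided into a perfect matching, the **rods**, and the remaining edges, the **wires**.
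- A plane drawing in general position, with rods drawn as segments and wires as simple polygonal arcs. Wires may cross one another, but no rod is crossed.
- A linear order $\prec$ on the wires.

A **schedule** assigns a real time $t(e)$ to each wire so that:

- **(S1)** if $e\prec e'$ cross, then $t(e)<t(e')$;
- **(S2)** each rod has an *early* end and a *late* end, and all wires at the early end have smaller times than all wires at the late end.

A **model** in a tree assigns complementary halves $h_u,h_v$ to the ends of each rod $uv$, so that $h_w\cap h_{w'}\ne\varnothing$ for every wire $ww'$.

**Proposition 8.** *From $\Gamma$ one can compute in polynomial time a simplicial 3-sphere $S(\Gamma)$ and a tetrahedron $\tau_0$ of it with these properties.*

**(a)** *Every merger tree of $S(\Gamma)$ carries a model of $\Gamma$ in which each half contains at least two tetrahedra.*

**(b)** *If $\Gamma$ has a schedule, then $S(\Gamma)$ has a shelling ending at $\tau_0$.*

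**(c)** *Suppose one end of each rod is chosen, and the chosen ends are linearly ordered. Suppose every wire has exactly one chosen end, and whenever $e\prec e'$ cross, the chosen end of $e$ strictly precedes that of $e'$. Then a construction of $S(\Gamma)$ can be computed from these data in polynomial time.*

### The sphere

Regard the drawing as lying in a 2-sphere $F$. Surround each rod $r=uv$ by a thin rectangle, with different rectangles disjoint. Cut the rectangle across its middle by a segment $y_1y_2$, obtaining rectangles $D_u\ni u$ and $D_v\ni v$. Put
$$\Delta_u=uy_1y_2,\qquad \Delta_v=vy_1y_2,\qquad D_r=\Delta_u\cup\Delta_v.$$

For each wire $e$, take a thin disk $D_e$ containing $e$, whose rim meets $e$ exactly at its ends. With everything sufficiently thin, the following hold.

- $D_e$ meets $D_w$ only if $w$ is an end of $e$. In that case the intersection is a disk, cut off from $D_e$ by one arc of $\partial D_w$, and it meets $\Delta_w$ only at $w$.
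- If $e$ and $e'$ do not cross, then $D_e$ and $D_{e'}$ meet at most in a common end.

Triangulate $F$ so that all these disks are subcomplexes and each $\Delta_w$ is a single triangle. Keeping this triangulation fixed, stack the following pillows:

1. a lower cap $P_w^-$ with support $D_w$, for each vertex $w$;
2. a pillow $P_r$ with support $D_r$, for each rod $r$;
3. a pillow $P_e$ with support $D_e$ carrying $e$, for each wire, in the order $\prec$;
4. an upper cap $P_w^+$ with support $D_w$, for each vertex $w$.

Compactify $F\times\mathbb R$ by two points. The regions below and above the stack become 3-cells $B^-$ and $B^+$. We obtain a regular cell decomposition of the 3-sphere.

Identify each vertex $w$ of $\Gamma$ with the point over it on the upper disk of $P_w^-$. Only the two caps have $w$ in the interior of their support. So this point lies on the rim of the rod pillow and of every wire pillow at $w$. Each wire $ww'$ is thus an edge from $w$ to $w'$ in the complex.

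The pillow $P_r$ has a lower and an upper edge over $y_1y_2$. Subdivide the upper one by a vertex $y_3$, and join $y_3$ to $u$ and $v$ in the upper disk. Now $\partial P_r=H_u\cup H_v$, where

> $H_w$ is the part of $\partial P_r$ lying over $\Delta_w$, including both its lower and its upper face.

Substitute a copy of $R$ for each $P_r$, and call the resulting cell complex $X$. Let $Y$ consist of the wires, the spheres $\partial P_r$, and the edges $ux,xv$ of each copy of $R$. The copies are disjoint and the graph is simple, so $Y$ is a simplicial complex. Define
$$S(\Gamma)=X_Y,$$
and let $\tau_0$ be any tetrahedron in $B^+$.

The triangulation of $F$ is computable in time polynomial in the size of the drawing. Combinatorially, each pillow duplicates the cells inside its support and adds a bounded number of further cells. The ball $R$ is fixed, and $X_Y$ is no larger than the barycentric subdivision of $X$. So the whole computation takes polynomial time.

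### Proof of (a)

Apply Lemma 7 to each copy of $R$. A wire $ww'$ is an edge of $S(\Gamma)$ joining two disjoint copies. A tetrahedron containing this edge lies in neither copy, so it belongs to $h_w\cap h_{w'}$. ∎

### Proof of (b)

By the choice of supports, an order of the pillows is admissible provided that:

- every rod or wire pillow at $w$ comes after $P_w^-$ and before $P_w^+$;
- pillows of crossing wires come in the order $\prec$.

For each rod $r=uv$, name its ends so that $u$ is early. Choose a time $t(r)$ after all wire times at $u$ and before all wire times at $v$. Order the pillows as follows.

1. Take the lower caps of all early ends.
2. Proceed by increasing time, breaking ties arbitrarily. At time $t(e)$ take $P_e$. At time $t(r)$ take the consecutive block $(P_v^-,P_r,P_u^+)$.
3. Take the upper caps of all late ends.

By (S1) and (S2), this order is admissible. By Lemma 4, if we start with $B^-$, each pillow is attached along its lower disk.

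To use Lemma 6, however, we need $P_r$ to be attached along $H_u$. We achieve this by **reversing each block** to $(P_u^+,P_r,P_v^-)$. This does not affect attachments outside the block.

Let $Z=\{z\le f\}$ be the union of everything before the block. Let $g^-,g,g^+$ be the functions defining $P_v^-,P_r,P_u^+$. Since $g^-$ vanishes on $D_u$,
$$
\begin{aligned}
P_v^-&=\{p\in D_v,\quad f\le z\le f+g^-\},\\
P_r&=\{p\in D_r,\quad f+g^-\le z\le f+g^-+g\},\\
P_u^+&=\{p\in D_u,\quad f+g\le z\le f+g+g^+\}.
\end{aligned}
$$
The three attachments in the reversed order are as follows.

- The cap $P_u^+$ meets $Z$ over the part of $D_u$ where $g=0$. This is the closure of $D_u\setminus\Delta_u$, a disk.
- The pillow $P_r$ meets $Z$ over the part of $D_r$ where $g^-=0$, that is, in its lower face over $\Delta_u$. It meets $P_u^+$ in its upper face over $\Delta_u$. So it is attached exactly along $H_u$.
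- The cap $P_v^-$ meets $Z$ in its lower disk, and meets $P_r$ in its upper triangle over $\Delta_v$. These two disks intersect in a boundary edge over $y_1y_2$, so their union is a disk. The intersection $P_v^-\cap P_u^+$ already lies in $Z$.

By Lemma 6(2), the cells of the copy of $R$ can now be attached one at a time along disks, whichever pole is early. Finish with $B^+$ and apply Lemma 3. ∎

### Proof of (c)

For the chosen end $v$ of a rod $r=uv$, merge the pillows at $v$ into
$$N_v=P_v^-\ \cup\ \bigcup_{e\ni v}P_e\ \cup\ P_r\ \cup\ P_v^+.$$
Take first the lower caps of the unchosen ends. Then take the groups $N_v$ in the given order, with the pillows of each group in the displayed order. Finally take the upper caps of the unchosen ends. The hypotheses make this order admissible.

Hence $N_v$ meets the union of $B^-$ and the earlier pillows in a copy of
$$D_v\cup\Delta_u\cup\bigcup_{e\ni v}D_e.$$
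The hypotheses imply that wires at $v$ do not cross one another. So this set is $D_v$ with pairwise disjoint disks attached along boundary arcs, and it is a disk.

Each $N_v$ is shellable on its own. Start with $P_v^-$. Attach each $P_e$ along the disk over $D_e\cap D_v$. Attach $P_v^+$ along the disk over the closure of $D_v\setminus\Delta_v$. The pillow $P_r$ meets this union exactly in $H_v$, so Lemmas 6(2) and 3 give a shelling of $N_v$.

Thus $S(\Gamma)$ is obtained from $B^-$ by successively attaching shellable complexes along 2-disks, and finally attaching $B^+$ along a 2-sphere. By (F3) this gives a construction, computable in polynomial time. ∎

## 6. The reduction

Fix an instance $E_1,\dots,E_m\subset\{1,\dots,n\}$. We define two rod systems.

### The system $\Gamma_0$

Take a rod $u_{i0}v_{i0}$ for each element $i$, and a rod $u_{ij}v_{ij}$ whenever $i\in E_j$. For $E_j=\{i_1<\dots<i_k\}$, add the following wires of *index* $j$:

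- **ladder wires** $u_{i0}u_{ij}$ and $v_{i0}v_{ij}$, for each $i\in E_j$;
- **cycle wires** $v_{i_1j}u_{i_2j},\ v_{i_2j}u_{i_3j},\ \dots,\ v_{i_kj}u_{i_1j}$.

Place $u_{ij}$ at $(4i,j)$ and $v_{ij}$ at $(4i+1,j)$. Draw the two ladder wires with one bend each, at $(4i-j/m,\tfrac12)$ and $(4i+1+j/m,\tfrac12)$ respectively. Draw the cycle wires horizontally, except for the last, which has one bend midway at height $j+\tfrac12$. Perturb this bend if necessary for general position.

The ladders at each element are nested. **Every crossing is between a cycle wire of some index $j$ and a ladder wire of index $j'>j$.** Let $\prec$ put all cycle wires before all ladder wires.

### The system $\Gamma_1$

For every vertex $w$ of $\Gamma_0$, add an **anchor rod** $a_wb_w$ and wires $wa_w,wb_w$. Draw these three edges as a small triangle at $w$ that crosses nothing drawn so far.

Then join every two vertices $a_w,a_{w'}$ by an *$a$-wire*, and every two vertices $b_w,b_{w'}$ by a *$b$-wire*. Draw these as polygonal arcs of polynomial complexity that avoid crossing the rods. Extend $\prec$ so that the $a$-wires come first and the $b$-wires last.

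**Lemma 9.** *If the instance is splittable, then $\Gamma_1$, and hence $\Gamma_0$, has a schedule.*

*Proof.* Fix a valid colouring. For red $i$, declare all $u_{ij}$ early, including $j=0$. For blue $i$, declare all $v_{ij}$ early. Declare every $a_w$ early.

Each rod $u_{ij}v_{ij}$ with $j\ge1$ meets two cycle wires, and requires the one at its early end to come first. For fixed $j$, these requirements orient a cycle of length $|E_j|$. Both colours occur in $E_j$, so this orientation is acyclic. We can therefore satisfy the requirements with times in the open interval $(j,j+1)$.

Assign the remaining times as follows.

| Wire | Time |
|---|---|
| ladder wire of index $j$ between early ends | $j$ |
| ladder wire between late ends | $m+1$ |
| $wa_w$ and $wb_w$, for $w$ early | $-1$ and $0$ |
| $wa_w$ and $wb_w$, for $w$ late | $m+2$ and $m+3$ |
| $a$-wires | below $-1$, increasing with $\prec$ |
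| $b$-wires | above $m+3$, increasing with $\prec$ |

We check (S2) for the three kinds of rod.

- At $u_{i0}v_{i0}$, times at the early end are at most $m$, and times at the late end are at least $m+1$.
- At $u_{ij}v_{ij}$ with $j\geq1$, the last wire at the early end and the first wire at the late end are its two cycle wires. They are correctly ordered.
- At an anchor rod, the corresponding two wires are $wa_w$ and $wb_w$. They too are correctly ordered.

For (S1), a cycle wire of index $j$ has time below $j+1$, while every ladder wire crossing it has time at least $j+1$. All other crossings involve an $a$-wire or a $b$-wire, and respect $\prec$ by construction. ∎

**Lemma 10.** *Suppose $\Gamma_0$ has a model in a tree, and some path $\Pi$ of the tree meets every half $h_w$. Then the instance is splittable.*

*Proof.* The path meets both halves of every rod $r$, so it contains the tree edge defining them. Number the edges of $\Pi$ consecutively, and let $p(r)$ be the number of this edge. Call $w$ *low* if $h_w$ contains the first node of $\Pi$, and *high* otherwise. Each rod has one end of each type.

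The low half of $r$ consists of the nodes that project to $\Pi$ before edge $p(r)$. The high half consists of those that project after it. Since the halves at the two ends of a wire intersect, we have:

> If a wire joins the high end of $r$ to the low end of $r'$, then $p(r)<p(r')$.

If $u_{i0}$ and $u_{ij}$ had different types, the two ladder wires between their rods would give opposite strict inequalities. So they have the same type. Colour $i$ red if $u_{i0}$ is low, and blue otherwise.

Suppose $E_j$ is all red, and let $r_1,\dots,r_k$ be its rods in order. Its cycle wires give
$$p(r_1)<p(r_2)<\dots<p(r_k)<p(r_1),$$
which is impossible. If $E_j$ is all blue, all these inequalities are reversed, which is also impossible. ∎

### Proof of Theorem 1

Let $S=S(\Gamma_1)$. If the instance is splittable, Lemma 9 and Proposition 8(b) give a shelling of $S$ ending at $\tau_0$.

Suppose $S$ is constructible. By Proposition 8(a), $\Gamma_1$ has a model in a tree. The $a$-wires force the subtrees $h_{a_w}$ to intersect pairwise. By the Helly property of subtrees, they have a common node $\alpha$. Likewise, the subtrees $h_{b_w}$ have a common node $\beta$.

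Let $\Pi$ be the path from $\alpha$ to $\beta$. It contains the tree edge of every anchor rod. For each vertex $w$ of $\Gamma_0$, the subtree $h_w$ meets both $h_{a_w}$ and $h_{b_w}$. It therefore contains the edge between them, and so meets $\Pi$. By Lemma 10, the instance is splittable. This proves the theorem for 3-spheres.

For 3-balls, delete the facet $\tau_0$. If the instance is splittable, the resulting ball is shellable. If the ball is constructible, then so is $S$, by attaching $\tau_0$ along its boundary, and the instance is splittable.

For $d>3$, take $d-3$ suspensions of the sphere or $d-3$ cones over the ball, and apply (F2). ∎

### Proof of Theorem 2

Let $S=S(\Gamma_0)$. Choose the ends $v_{ij}$ for $j\ge1$, in order of increasing $j$, followed by the ends $u_{i0}$. Every wire has exactly one chosen end.

The chosen end of a cycle wire of index $j$ has the form $v_{ij}$. The chosen end of a ladder wire crossing it is either some $v_{i'j'}$ with $j'>j$, or some $u_{i'0}$. In both cases it comes later. So Proposition 8(c) computes a construction of $S$ for every instance.

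If the instance is splittable, $S$ is shellable by Lemma 9 and Proposition 8(b).

Conversely, a shelling gives a merger tree whose inner nodes form a path $\Pi$. Each half in the model from Proposition 8(a) contains two tetrahedra, and hence an inner node. So every half meets $\Pi$, and the instance is splittable by Lemma 10.

For $d>3$, suspend both the sphere and its construction, and apply (F2). ∎
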